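\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\VFP}{\mathrm{VFP}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\dtr}{dtr}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ext}{Ext}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

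\title[Brown's formula for the complete Euler characteristic]
{Brown's formula for the complete Euler characteristic: counterexamples and a $p$-adic replacement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Brown and of Chatterji and Mislin that the complete Euler characteristic of a group, evaluated at an element of finite order, is the Euler characteristic of the centralizer. For groups that are virtually of type $\FP$, we show that this value is determined by the centralizer if the order is a prime power, and need not be for any other order.

\smallskip\noindent
Key words: Dennis trace, Hattori--Stallings rank, Euler characteristic, Burnside ring, finiteness properties of groups.\\
Mathematics Subject Classification 2020: 20J05, 19A31, 19D55.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction and statement of results}

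Let $R$ be a commutative ring. A group $G$ is of \emph{type $\FP$ over $R$} if the trivial module $R$ has a resolution $P_*$ of finite length by finitely generated projective $RG$-modules. The element $\sum_i(-1)^i[P_i]\in K_0(RG)$ is then called the \emph{Euler class} of $G$. The Dennis trace in degree zero, or \emph{Hattori--Stallings rank},
\[
\dtr\colon K_0(RG)\to \HH_0(RG)=\bigoplus_{(s)\in\con G}R ,
\]
sends the image of an idempotent matrix to the sum of its diagonal entries. Here $\con G$ is the set of conjugacy classes of $G$. Let $E(G;R)(s)$ be the coefficient at $(s)$ of the trace of the Euler class. The function $E(G)=E(G;\IQ)$ is the \emph{complete Euler characteristic} of $G$, and $e(G)=E(G)(1)$ is its \emph{Euler characteristic}, see \cite{Bass}.

Write $Z_G(s)$ for the centralizer of $s$. In 1982 Brown \cite{Brown82} proposed that, under finiteness conditions on the centralizers,
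\begin{equation}\label{eq:Brown}
E(G)(s)=\begin{cases} e(Z_G(s)) & \text{if $s$ has finite order,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
He verified this in many cases, among them the groups with a cocompact model for the classifying space $\underline{E}G$ for proper actions. Chatterji and Mislin \cite[Conjecture~1]{CM} gave the conjecture a precise and more general form: if $G$ is of type $\FP$ over $\IC$ and the centralizers of its elements of finite order have finite $L^2$-Betti numbers, then $E(G)(s)$ is the $L^2$-Euler characteristic of $Z_G(s)$.

The second line of \eqref{eq:Brown} is a case of the Bass Conjecture, which is proved for all groups in the recent preprint \cite{OpenAI}. This paper is about the first line, which to our knowledge has remained open.

\begin{question}\label{que}
Suppose that the centralizer of every element of finite order in $G$, including $G$ itself, is of type $\FP$ over $\IQ$. Is $E(G)(s)=e(Z_G(s))$ for all $s$ of finite order?
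\end{question}

A group of type $\FP$ over $\IQ$ has finite $L^2$-Betti numbers, and its $L^2$-Euler characteristic equals $e$. Indeed, the von Neumann dimension of a finitely generated projective module is the coefficient of $1$ in its trace, compare \cite[Chapter~6]{Lueck}. A negative answer to Question~\ref{que} therefore also disproves the conjecture of Chatterji and Mislin. We show that the answer is negative and that the error can be prescribed.

\begin{theorem}[Main Result]\label{the:main}\mbox{}\\
Let $C$ be a cyclic group of order $n$. Let $d\colon C\to\IZ$ be a function such that $d(1)=0$ and $d(s)$ depends only on the subgroup $\langle s\rangle$. Then there is a residually finite group $G=G_0\rtimes C$ with the following properties:
\begin{enumerate}
\item $G_0$ has a finite classifying space;
\item every finite subgroup of $G$ is conjugate to a subgroup of $C$;
\item for each $s\in C$, the group $Z_G(s)$ is finitely presented and of type $\FP$ over $\IQ$;
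\item for each $s\in C$, one has $E(G)(s)-e(Z_G(s))=d(s)/n$.
\end{enumerate}
\end{theorem}

For instance, take $n=2$ and $d(s)=1$ for the involution $s$. The sum of the coefficients of $E(G)$ is the integer $\sum_i(-1)^i\dim H_i(G;\IQ)$, and in our example only the classes of $1$ and $s$ contribute. So the sum of $e(Z_G(g))$ over the conjugacy classes of elements $g$ of finite order is not even an integer.

No finiteness condition on the single group $Z_G(s)$ can save the formula.

\begin{theorem}[Failure for finite centralizers]\label{the:finite}\mbox{}\\
Let $C=\langle s\rangle$ be cyclic of order $n\geq2$. There is a group $G=G_0\rtimes C$, with $G_0$ torsion-free, which satisfies the hypothesis of Question~\ref{que} and for which
\[
Z_G(s)=C\qquad\text{and}\qquad E(G)(s)=0\neq 1/n=e(C).
\]
If $n$ is not a prime power, one can arrange that $G_0$ has a finite classifying space.
\end{theorem}

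The restriction on $n$ in the last sentence is necessary. To explain this we need a $p$-adic Euler characteristic.

\begin{notation}\label{not:ep}
A group is of \emph{type $\VFP$} if it has a subgroup of finite index which is of type $\FP$ over $\IZ$. Such a group is of type $\FP$ over $\IQ$.

Let $p$ be a prime. Suppose that a group $Z$ has a torsion-free subgroup $Z_0$ of finite index which is of type $\FP$ over $\IZ/p^k$ for all $k\geq1$. The elements $E(Z_0;\IZ/p^k)(1)$ are compatible under reduction, and we put
\[
e_p(Z)=\frac1{[Z:Z_0]}\,\lim_k E(Z_0;\IZ/p^k)(1)\;\in\;\IQ_p .
\]
Restriction to a subgroup of finite index multiplies the coefficient of $1$ by the index, so $e_p(Z)$ does not depend on $Z_0$. If $Z$ is of type $\VFP$, then $e_p(Z)=e(Z)$.
\end{notation}

\begin{theorem}[The $p$-adic formula]\label{the:padic}\mbox{}\\
Let $G$ be of type $\VFP$, and let $s\in G$ have $p$-power order. Then $e_p(Z_G(s))$ is defined, and
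\[
E(G)(s)=e_p(Z_G(s)).
\]
\end{theorem}

No assumption on the centralizer is made here. The same method shows that Brown's formula becomes true when the finiteness conditions are imposed over $\IZ$.

\begin{theorem}[Brown's formula under integral hypotheses]\label{the:integral}\mbox{}\\
Let $s\in G$ have finite order. If the centralizers of all powers of $s$, including $G$, are of type $\VFP$, then $E(G)(s)=e(Z_G(s))$.
\end{theorem}

Comparing the groups in Theorem~\ref{the:finite} with $C$ itself, and using Theorem~\ref{the:padic}, we obtain the following dichotomy.

\begin{corollary}
Fix $n\geq2$. Among groups $G$ of type $\VFP$ with an element $s$ of order $n$, the number $E(G)(s)$ is a function of the isomorphism type of $Z_G(s)$ if and only if $n$ is a prime power. Among groups of type $\FP$ over $\IQ$, it is such a function for no $n$.
\end{corollary}

\begin{remark}
By \cite{OpenAI}, the conditions on $d$ in Theorem~\ref{the:main} are necessary. Suppose that $G=G_0\rtimes C$ satisfies (i)--(iii). Since traces vanish at elements of infinite order, projecting to $C$ shows that $nE(G)(s)$ is the Lefschetz number of $s$ on $H_*(G_0;\IQ)$. For the same reason $n\,e(Z_G(s))$ is the Euler characteristic of $H_*(Z_{G_0}(s);\IQ)$. Both are integers depending only on $\langle s\rangle$. None of our proofs uses \cite{OpenAI}.
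\end{remark}

\begin{remark}[Earlier work]
L\"uck and Reich \cite{LR} evaluate the Dennis trace on classes coming from finite cyclic subgroups, one conjugacy class at a time. Their tools are the decomposition of the cyclic nerve of a transport groupoid and an idempotent $\theta_C$ in the rational Burnside ring which isolates the generators of $C$. We realize these idempotents by mapping telescopes, and the cyclic symmetry that we apply to a single component of the trace resembles that of the cyclic nerve.

Finite extensions of Bestvina--Brady groups \cite{BB} were introduced as a source of counterexamples by Leary and Nucinkis \cite{LN}. Leary \cite{Leary} extended this to infinite complexes with a cocompact action of $\IZ$. Our groups differ from his in that the height homomorphism is non-zero on this copy of $\IZ$. We use a complex of cosets in place of Morse theory, in the spirit of \cite{MMV}. The telescope behind the last sentence of Theorem~\ref{the:finite} is due to Conner and Floyd \cite{CF}.

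Congruences for traces of $p$-th powers are classical, see \cite{Bass,Linnell}, and Theorem~\ref{the:congruence} below is an analogue of Brauer's Second Main Theorem. The treatment of the singular set in Section~\ref{sec:domination} follows \cite[Chapter~X]{BrownBook}. Theorem~\ref{the:integral} is close to the positive results of \cite{Brown82}; we include it to mark the boundary of the counterexamples.
\end{remark}

\medskip
The sections are as follows.
\smallskip

\begin{tabular}{ll}
\ref{sec:outline}. & Outline of the method\\
\ref{sec:proofs}. & Proofs\\
\ref{sec:telescopes}. & Telescopes for finite cyclic groups\\
\ref{sec:groups}. & Evaluating the trace of the Euler class\\
\ref{sec:traces}. & Traces of finite maps\\
\ref{sec:domination}. & Finite domination modulo $p$\\
\ref{sec:congruence}. & The congruence\\
& References
\end{tabular}

\section{Outline of the method}\label{sec:outline}

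Let $C$ be a cyclic group of order $n$, and let $T=\langle t\rangle$ be infinite cyclic. A \emph{periodic $C$-complex} is a flag complex $L$, possibly empty, with a simplicial action of $T\times C$ such that
\begin{itemize}
\item there are finitely many orbits of simplices;
\item $T$ acts freely on the set of simplices;
\item an element which preserves a simplex fixes its vertices.
\end{itemize}
Simplices are non-empty unless we say otherwise. The stabilizer of a simplex is finite and therefore lies in $C$. For $s\in C$, the fixed set $L^s$ is a full subcomplex and is again a periodic $C$-complex.

Let $A_L$ be the right-angled Artin group of $L$. It is generated by the vertices of $L$, and two generators commute if they are adjacent. Put $\Gamma=A_L\rtimes(T\times C)$ and define
\[
\psi\colon\Gamma\to\IZ,\qquad \psi(v)=1\ \text{ for each vertex }v,\qquad \psi(t)=1,\qquad\psi(C)=0.
\]
Our examples are the groups $G(L)=\ker\psi$. We have $G(L)=G_0(L)\rtimes C$, where $G_0(L)=G(L)\cap(A_L\rtimes T)$ is torsion-free.

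A \emph{$q$-flag} in $L$ is a chain $\sigma_0\subsetneq\dots\subsetneq\sigma_q$ of simplices. Call it \emph{rooted} if $\sigma_0$ is a vertex. Put
\[
c(L)=\sum_q(-1)^q\cdot\#\{\text{$T$-orbits of rooted $q$-flags}\}.
\]
If $H_*(L;\IQ)$ is finite dimensional, let $\Lambda(s;L)$ be the Lefschetz number of $s$ on it, and put $\chi(L)=\Lambda(1;L)$. All these numbers are zero for empty $L$.

\begin{theorem}[The trace of the Euler class]\label{the:GL}\mbox{}\\
Let $L$ be a periodic $C$-complex and $G=G(L)$.
\begin{enumerate}
\item The group $G$ is residually finite, each of its finite subgroups is conjugate to a subgroup of $C$, and $Z_G(s)=G(L^s)$ for $s\in C$.
\item If $L$ is simply connected, then $G$ is finitely presented. If $L$ is contractible, then $G_0(L)$ has a finite classifying space.
\item If $H_*(L;\IQ)$ is finite dimensional, then $G$ is of type $\FP$ over $\IQ$, its Euler class is induced from $K_0(\IQ C)$, and
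\[
n\cdot E(G)(s)=c(L^s)+1-\Lambda(s;L)\qquad\text{for all } s\in C.
\]
\end{enumerate}
\end{theorem}

Suppose that $L$ and $L^s$ have finite dimensional rational homology. Applying (iii) to the pairs $(L,s)$ and $(L^s,1)$ gives
\begin{equation}\label{eq:defect}
E(G)(s)-e(Z_G(s))=\frac{\chi(L^s)-\Lambda(s;L)}{n}.
\end{equation}
So Brown's formula for $G(L)$ amounts to the Lefschetz fixed point formula for the periodic map $s$ of the non-compact space $L$. The following complexes violate the latter.

\begin{proposition}\label{prop:complexes}
For each of the following conditions there is a periodic $C$-complex $L$ which satisfies it and for which $H_*(L^s;\IQ)$ is finite dimensional for all $s\in C$.
\begin{enumerate}
\item Given $d$ as in Theorem~\ref{the:main}, the complex $L$ is contractible, each $L^s$ is simply connected, and $\chi(L^s)=1+d(s)$.
\item Given $n\geq2$, one has $L^s=\varnothing$ and $\Lambda(s;L)=1$ for all $s\neq1$.
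\item Given that $n$ is not a prime power, $L$ is contractible and $L^s=\varnothing$ for every generator $s$.
\end{enumerate}
\end{proposition}

For the positive results we compute $E(G)(s)$ on a complex that need not be cocompact. Let $G$ be any group with a torsion-free normal subgroup $G_0$ of finite index. Let $X$ be a finite dimensional contractible proper $G$-$CW$-complex, and let $s\in G$.

\begin{proposition}\label{prop:lambda}
For every commutative ring $R$ over which $G_0$ is of type $\FP$ there is an element $\lambda_s(X;R)\in R$ with the following properties.
\begin{enumerate}
\item It is natural in $R$ and depends only on the action of $G_0\langle s\rangle$ on $X$.
\item If $G$ is of type $\FP$ over $R$ and the orders of its finite subgroups are invertible in $R$, then
\[
\lambda_s(X;R)=[Z_G(s):Z_{G_0}(s)]\cdot E(G;R)(s).
\]
\end{enumerate}
\end{proposition}

\begin{theorem}[Reduction to a fixed set]\label{the:congruence}\mbox{}\\
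Suppose that $G_0$ is of type $\FP$ over $\IZ$ and that $X$ is a finite dimensional model for $\underline EG$. Let $s$ have finite order, and write $s=uv$, where $u$ and $v$ are the $p$-part and the prime-to-$p$ part of $s$. Then, for every $k\geq1$, the group $Z_{G_0}(u)$ is of type $\FP$ over $\IZ/p^k$, and
\[
\lambda_s(X;\IZ)\equiv\lambda_v(X^u;\IZ/p^k)\pmod{p^k}.
\]
The right-hand side is formed with respect to $Z_{G_0}(u)\subseteq Z_G(u)$.
\end{theorem}

\section{Proofs}\label{sec:proofs}

Here we deduce the theorems of the introduction from the four statements of Section~\ref{sec:outline}. These are proved in Sections~\ref{sec:telescopes}--\ref{sec:congruence}.

\subsection*{Proof of Theorem~\ref{the:main}}
Take $G=G(L)$, with $L$ as in Proposition~\ref{prop:complexes}(i). Theorem~\ref{the:GL}, applied to $L$ and to each $L^s$, gives residual finiteness and (i)--(iii). Since $L$ is contractible, $\Lambda(s;L)=1$, and (iv) is \eqref{eq:defect}.\qed

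\subsection*{Proof of Theorem~\ref{the:finite}}
Take $G=G(L)$, with $L$ as in Proposition~\ref{prop:complexes}(ii), or as in Proposition~\ref{prop:complexes}(iii) if $n$ is not a prime power. Theorem~\ref{the:GL} gives the finiteness assertions. In both cases $L^s$ is empty and $\Lambda(s;L)=1$. Hence $Z_G(s)=G(\varnothing)=C$ and $nE(G)(s)=0+1-1=0$.\qed

\subsection*{Proof of Theorem~\ref{the:padic}}
Choose a normal subgroup $G_0$ of finite index and of type $\FP$ over $\IZ$. Since $G$ has finite virtual cohomological dimension, it has a finite dimensional model $X$ for $\underline EG$, see \cite[VIII.11]{BrownBook}. Put $Z_0=Z_{G_0}(s)$. We apply Theorem~\ref{the:congruence} with $u=s$ and $v=1$, and Proposition~\ref{prop:lambda} to $G$ over $\IQ$ and to $Z_0$ over $\IZ/p^k$. This gives
\[
[Z_G(s):Z_0]\cdot E(G)(s)=\lambda_s(X;\IZ)\equiv\lambda_1(X^s;\IZ/p^k)=E(Z_0;\IZ/p^k)(1)
\]
modulo $p^k$. Now pass to the limit over $k$.\qed

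\subsection*{Proof of Theorem~\ref{the:integral}}
We use induction on the order of $s$, the case $s=1$ being trivial. Choose $G_0$ and $X$ as before, and a prime $p$ dividing the order of $s$. Write $s=uv$ as in Theorem~\ref{the:congruence} and put $G'=Z_G(u)$.

The group $G'$ is of type $\VFP$. Its subgroup $Z_{G_0}(u)$ has finite index and finite cohomological dimension, so it is of type $\FP$ over $\IZ$. Thus the integer $\lambda_v(X^u;\IZ)$ is defined. It is congruent to $\lambda_s(X;\IZ)$ modulo every power of $p$, hence equal to it. The centralizers of $v$ in $G'$ and in $Z_{G_0}(u)$ are $Z_G(s)$ and $Z_{G_0}(s)$, so Proposition~\ref{prop:lambda} yields $E(G)(s)=E(G')(v)$.

Each $Z_{G'}(v^j)=Z_G(uv^j)$ is the centralizer of a power of $s$. The induction hypothesis therefore gives $E(G')(v)=e(Z_{G'}(v))=e(Z_G(s))$.\qed

\section{Telescopes for finite cyclic groups}\label{sec:telescopes}

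\begin{lemma}\label{lem:telescope}
Let $f\colon K\to K$ be a $C$-map of a finite $C$-$CW$-complex. Then the bi-infinite mapping telescope of $f$ is $C$-homotopy equivalent to a periodic $C$-complex $L$. In particular, $H_*(L^s)$ is the colimit of $H_*(K^s)$ under iteration of $f$, and $H_*(L^s;\IQ)$ is finite dimensional.
\end{lemma}

\begin{proof}
We may assume that $f$ is cellular. Its mapping torus is a finite $C$-$CW$-complex, and so is $C$-homotopy equivalent to a finite simplicial $C$-complex $M$, see \cite[Appendix]{OS}. The projection of the mapping torus to $S^1$ is $C$-invariant. Pulling back $\mathbb R\to S^1$ gives a covering $\widetilde M\to M$ with an action of $T\times C$, and $\widetilde M$ is equivariantly homotopy equivalent to the telescope. Let $L$ be its barycentric subdivision. This is a flag complex in which an element preserving a simplex fixes its vertices. The deck group $T$ acts freely, with finitely many orbits of simplices.
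\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complexes}]
In each case we construct $(K,f)$ and apply Lemma~\ref{lem:telescope}.

(i) Let $A(C)$ be the Burnside ring and $\mu$ the M\"obius function. For a subgroup $D\neq1$ put
\[
x_D=\sum_{F\leq D}|F|\,\mu([D:F])\,[C/F]\in A(C).
\]
In the notation of \cite[Section~1]{LR}, this is $\ind_D^C(|D|\,\theta_D)$. Counting fixed points of a subgroup $E$ gives
\[
\sum_{E\leq F\leq D}n\,\mu([D:F]),
\]
which is $n$ for $E=D$ and $0$ otherwise.

By the identification of $A(C)$ with the zeroth equivariant stable stem \cite[II.8]{tD}, there are a real representation $V$ and a pointed $C$-map $f_D\colon S^V\to S^V$ whose degree on the $E$-fixed sphere is $n$ for $E=D$ and $0$ otherwise. Adding trivial summands to $V$ does not change these degrees. So we may assume that $\dim V^C\geq2$, and we may prescribe the parity of $\dim V^D$.

Write $d(D)$ for the value of $d$ on a generator of $D$. For each $D$ with $d(D)\neq0$, take $|d(D)|$ copies of $(S^V,f_D)$, where $(-1)^{\dim V^D}$ is the sign of $d(D)$. Let $(K,f)$ be the wedge of all these; it is a point if $d=0$. Each $K^E$ is a wedge of spheres of dimension at least two, so $L^E$ is simply connected. The reduced homology of $L^E$ is a sum of $|d(E)|$ copies of $\IZ[1/n]$, in degrees of the prescribed parity. Hence $\chi(L^E)=1+d(E)$. For $E=1$ the reduced homology vanishes, so $L$ is contractible.

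(ii) Let $C$ act freely on $S^1$ by rotations. Form $K$ by attaching a $2$-sphere at each point of one orbit. The action on $K$ is free, and $H_2(K)=\IZ C$. Define $f$ as the identity on $S^1$. On one of the spheres let it be a based map to $K$ representing $\sum_{s\in C}s$, and extend equivariantly. Then $H_i(L;\IQ)$ is the trivial representation $\IQ$ for $i=0,1,2$, and is zero otherwise. So $\Lambda(s;L)=1$ for all $s$, and $L^s$ is empty for $s\neq1$.

(iii) This is the construction of \cite{CF}. Let $p\neq q$ be primes dividing $n$. Let a generator of $C$ act on $K=S^3\subset\IC^2$ by $(z,w)\mapsto(\zeta_pz,\zeta_qw)$, where $\zeta_p,\zeta_q$ are primitive roots of unity of orders $p,q$. Then $K^C$ is empty.

Choose a positive multiple $a$ of $q$ with $a\equiv1\bmod p$, and a positive multiple $b$ of $p$ with $b\equiv1\bmod q$. Normalizing $(z,w)\mapsto(z^a,w^b)$ gives an equivariant map of degree $ab$. The action factors through an orientation preserving action of $\IZ/pq$, and there is a small ball with $pq$ disjoint translates. An equivariant modification on these balls changes the degree by any prescribed multiple of $pq$. So there is an equivariant map $f$ of degree zero, and its telescope is contractible.
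\end{proof}

\section{Evaluating the trace of the Euler class}\label{sec:groups}

In this section we prove Theorem~\ref{the:GL}. Write $A=A_L$ and $G=G(L)$. For a simplex $\sigma$, let $A_\sigma$ be the free abelian subgroup generated by its vertices, and put $A_\varnothing=1$.

Let $\Delta$ be the realization of the poset of all cosets $aA_\sigma$, where $a\in A$ and $\sigma$ is a simplex or empty. The group $\Gamma$ acts on it. For finite $L$, this is the modified Deligne complex of $A$. It is a subdivision of a complete $\mathrm{CAT}(0)$ cube complex whose cubes correspond to the intervals of the poset \cite[Theorem~4.3.5]{CD}. In general, $\Delta$ is the increasing union of the complexes belonging to the finite full subcomplexes of $L$. So $\Delta$ is contractible.

Let $\Delta'\subseteq\Delta$ be spanned by the cosets with $\sigma\neq\varnothing$. The link of a remaining vertex $\{a\}$ lies in $\Delta'$ and is a copy of the barycentric subdivision $L'$ of $L$. The complex $\Delta$ arises from $\Delta'$ by attaching cones on these links.

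\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item The group $G$ acts transitively on the cone points, and the stabilizer of $\{1\}$ is $C$.
\item The $G$-orbits of $q$-simplices of $\Delta'$ correspond bijectively to the $(T\times C)$-orbits of $q$-flags $\varphi=(\sigma_0\subsetneq\dots\subsetneq\sigma_q)$ in $L$. The simplex $A_{\sigma_0}\subset\dots\subset A_{\sigma_q}$ has stabilizer $B_\varphi\times C_\varphi$ in $G$, where $C_\varphi\leq C$ is the stabilizer of $\varphi$ and $B_\varphi=\ker(\psi|A_{\sigma_0})\cong\IZ^{\dim\sigma_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone points form the $\Gamma$-set $\Gamma/(T\times C)$. Since $\psi(t)=1$, we have $\Gamma=GT$ and $G\cap(T\times C)=C$. This proves (i).

Every simplex of $\Delta'$ is an $A$-translate of one of the displayed form. Two displayed simplices lie in the same $\Gamma$-orbit if and only if their flags lie in the same $(T\times C)$-orbit. The stabilizer in $\Gamma$ is generated by $A_{\sigma_0}$ and $C_\varphi$. These commute, because $C_\varphi$ fixes the vertices of $\sigma_0$. As $\psi(A_{\sigma_0})=\IZ$, each $\Gamma$-orbit is a single $G$-orbit, and (ii) follows.
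\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:GL}]
(i) An element of $\Gamma$ outside $A$ survives in the residually finite group $T\times C$. Let $1\neq a\in A$ be a word in a finite set $W$ of vertices. The complex $L$ is locally finite. So, for large $m$, the quotient of its $1$-skeleton by $\langle t^m\rangle$ is a finite graph without loops, and it contains the graph spanned by $W$ as an induced subgraph. If $\overline A$ is the right-angled Artin group of this quotient, then $a$ survives in the residually finite group $\overline A\rtimes(\IZ/m\times C)$. Hence $\Gamma$ and $G$ are residually finite.

A finite subgroup $F\leq G$ lies in $A_{L_0}\rtimes C$ for some finite $C$-invariant full subcomplex $L_0$. It fixes a point of the $\mathrm{CAT}(0)$ complex belonging to $L_0$, and hence a vertex $aA_\sigma$. Then $a^{-1}Fa$ lies in $A_\sigma\times C_\sigma$, where $C_\sigma$ is the stabilizer of $\sigma$ in $C$, and so it lies in $C$. Since $\Gamma=GT$ and $T$ centralizes $C$, the conjugating element can be chosen in $G$.

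To compute centralizers, it suffices to show that $s\in C$ fixes only the elements of $A_{L^s}$ in $A$. Let $a\neq1$ be fixed by $s$. Consider the vertices $v$ such that some shortest word for $a$ begins with $v$ or $v^{-1}$. By the normal form theorem for right-angled Artin groups \cite{Servatius}, they are pairwise adjacent, so they span a simplex. The element $s$ preserves this simplex and therefore fixes its vertices. Thus $a=v^{\pm1}a'$, where $v\in L^s$ and $a'$ is a shorter fixed element. Induction gives $a\in A_{L^s}$. Hence $Z_\Gamma(s)=A_{L^s}\rtimes(T\times C)$ and $Z_G(s)=G(L^s)$.

(ii) If $L$ is simply connected, then so is $\Delta'$, by van Kampen's Theorem. By Lemma~\ref{lem:cells}, the action of $G$ on $\Delta'$ is cocompact with finitely generated abelian stabilizers. So $G$ is finitely presented \cite{Brown84}.

If $L$ is contractible, then so is $\Delta'$. The group $G_0(L)$ acts cocompactly on it, with free abelian stabilizers of finite rank. Replacing each cell in the Borel construction by its product with a torus gives a finite classifying space, see \cite[Section~6.1]{Geoghegan}.

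(iii) Consider the exact sequence of complexes of $\IQ G$-modules
\[
0\to\CC_*(\Delta';\IQ)\to\CC_*(\Delta;\IQ)\to\CC_*(\Delta,\Delta';\IQ)\to0 .
\]
The middle term is a resolution of $\IQ$. We show that the outer terms are perfect and compute their classes in $K_0(\IQ G)$.

By Lemma~\ref{lem:cells}(i), the right-hand term is $\IQ G\otimes_{\IQ C}\widetilde\CC_{*-1}(L';\IQ)$, where the tilde denotes the augmented complex. The ring $\IQ C$ is semisimple, so $\widetilde\CC_*(L';\IQ)$ is homotopy equivalent to its homology. Hence this term is perfect, with class $-\ind_C^G\sum_i(-1)^i[\widetilde H_i(L;\IQ)]$.

The left-hand term is built from finitely many modules $\IQ[G/(B_\varphi\times C_\varphi)]$. If $B_\varphi$ has rank $r$, the Koszul complex resolves such a module by $\binom ri$ copies of the projective module $\IQ[G/C_\varphi]$ in degree $i$. Its class is zero for $r\geq1$. For $r=0$, that is, for rooted $\varphi$, its class is $\ind_C^G[\IQ[C/C_\varphi]]$.

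Let $\Phi_q$ be the finite $C$-set of $T$-orbits of rooted $q$-flags. We have shown that $G$ is of type $\FP$ over $\IQ$, with Euler class $\ind_C^G\xi$, where
\[
\xi=\sum_q(-1)^q[\IQ\Phi_q]-\sum_i(-1)^i[\widetilde H_i(L;\IQ)]\in K_0(\IQ C).
\]
Suppose that $s\in C$ fixes the $T$-orbit of a flag, say $s\varphi=t^j\varphi$. Then $t^{-j}s$ stabilizes $\varphi$, so $j=0$ and $\varphi$ is a flag in $L^s$. The character of $\xi$ is therefore
\[
\chi_\xi(s)=c(L^s)-(\Lambda(s;L)-1).
\]
As this character is rational, $\dtr(\xi)=\frac1n\sum_{s\in C}\chi_\xi(s)\,s$. The trace commutes with induction. Finally, distinct elements of $C$ are not conjugate in $G$, because $G$ retracts onto $C$. This gives the formula.
\end{proof}

\section{Traces of finite maps}\label{sec:traces}

We return to the setting of Proposition~\ref{prop:lambda}. Put $G_1=G_0\langle s\rangle$ and $Z=Z_{G_0}(s)$. In this section, $S$ and $S'$ are $G_1$-sets on which $G_0$ acts freely, and all maps $R[S]\to R[S']$ are $RG_0$-linear. We call such a map $f$ \emph{equivariant} if it also commutes with $s$. We call it \emph{finite} if its image lies in the span of finitely many $G_0$-orbits, or equivalently of finitely many $G_1$-orbits. A composition is finite as soon as one factor is. Write $f(x,y)$ for the coefficient of $y$ in $f(x)$.

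\begin{lemma}\label{lem:finite}
Let $f_i\colon R[S_{i-1}]\to R[S_i]$, for $1\leq i\leq N$, be maps with $S_N=S_0$. Let $S''\subseteq S_0$ be a finite union of $G_0$-orbits. Then there are only finitely many $Z$-orbits of tuples $(x_0,\dots,x_N)$ with $x_0\in S''$, with $x_N=sx_0$, and with $f_i(x_{i-1},x_i)\neq0$ for all $i$.
\end{lemma}

\begin{proof}
Write $x_0=gy$, where $g\in G_0$ and $y$ belongs to a fixed finite set of orbit representatives. The tuple $(g^{-1}x_i)$ starts at $y$ and has non-zero coefficients at each step, so there are finitely many possibilities for it. Its last entry is $g^{-1}sg\cdot y$. Since $g^{-1}sg\in G_0s$ and $G_0$ acts freely, this entry determines $g^{-1}sg$, and hence the coset $Zg$.
\end{proof}

For a finite endomorphism $f$ of $R[S]$ we can therefore define
\[
\tau_s(f)=\sum_{x\in Z\backslash S}f(x,sx)\in R .
\]
This plays the role of the summand at $(s)$ in the decomposition of \cite[Section~9.1]{LR}.

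Suppose that $f\colon R[S]\to R[S']$ is equivariant, that $g\colon R[S']\to R[S]$ is any map, and that one of the two is finite. Then
\begin{equation}\label{eq:cyclic}
\tau_s(gf)=\tau_s(fg).
\end{equation}
Indeed, the left-hand side is the sum of $f(x,y)g(y,sx)$ over the $Z$-orbits of pairs $(x,y)$. The right-hand side is the sum of $g(y,x')f(x',sy)$ over the $Z$-orbits of pairs $(y,x')$. The substitution $x'=sx$ identifies the two sums term by term, and Lemma~\ref{lem:finite} shows that they are finite.

\begin{proof}[Proof of Proposition~\ref{prop:lambda}]
The cellular complex $\CC_*=\CC_*(X;R)$ is a bounded free $RG_0$-resolution of $R$. Its bases are the $G$-sets of cells, oriented equivariantly. The group $G_0$ is of type $\FP$ over $R$ if and only if the identity of $\CC_*$ is $RG_0$-homotopic to a finite chain map $f$. For the forward implication, pass through a finite projective resolution. For the converse, note that such an $f$ exhibits $\CC_*$ as a homotopy retract of the chain complex of a cocompact subcomplex. Given $f$, we put
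\[
\lambda_s(X;R)=\sum_i(-1)^i\tau_s(f_i).
\]
The differential $\partial$ is equivariant. By \eqref{eq:cyclic}, this alternating sum vanishes on $\partial h+h\partial$ whenever $h$ is finite. If $f'$ is another choice, then $f-ff'=f(1-f')$ and $f'-ff'=(1-f)f'$ are null-homotopic by finite homotopies. So $f$, $ff'$ and $f'$ give the same number. Thus $\lambda_s$ is well defined, and (i) is clear.

Under the hypotheses of (ii), $\CC_*$ is a projective $RG$-resolution. Choose a finite projective $RG$-resolution $P_*$ and mutually inverse $RG$-homotopy equivalences $\alpha\colon\CC_*\to P_*$ and $\beta\colon P_*\to\CC_*$. Write $P_i$ as the image of an idempotent $\pi_i$ on $RG^{m_i}$, and extend all maps by zero on the complement. Taking $f=\beta\alpha$ and using \eqref{eq:cyclic}, we find
\[
\lambda_s(X;R)=\sum_i(-1)^i\tau_s(\alpha_i\beta_i)=\sum_i(-1)^i\tau_s(\pi_i).
\]
For the endomorphism $x\mapsto x\sum_g a_gg$ of $RG$, the value of $\tau_s$ is
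\[
\sum_{x\in Z\backslash G}a_{x^{-1}sx}=[Z_G(s):Z]\sum_{g\in(s)}a_g .
\]
Applying this to the diagonal entries of the $\pi_i$ proves (ii).
\end{proof}

\section{Finite domination modulo $p$}\label{sec:domination}

We use the following criterion of Brown \cite{Brown75}. A bounded complex $P_*$ of projective modules over a ring is homotopy equivalent to a bounded complex of finitely generated projective modules if and only if all the functors $\Ext^j(P_*,-)$ on modules preserve filtered colimits. Similarly, a group is of type $\FP_\infty$ over $\IF_p$ if and only if its cohomology functors on modules over its $\IF_p$-group algebra preserve filtered colimits.

\begin{proposition}\label{prop:domination}
Let $G_0$ be a torsion-free normal subgroup of $G$, of type $\FP$ over $\IF_p$, such that $G/G_0$ is a finite cyclic $p$-group. Let $X$ be a finite dimensional model for $\underline EG$. Then the identity of $\CC_*(X;\IF_p)$ is $\IF_pG$-homotopic to a finite chain map.
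\end{proposition}

\begin{proof}
All coefficients are in $\IF_p$. Work in the homotopy category of complexes of $\IF_pG$-modules. Let $\mathcal T(G)$ be the thick subcategory generated by the modules $\IF_p[G/F]$ with $F$ finite. Its objects are homotopy retracts of bounded complexes of finitely generated modules. So it suffices to prove that $\CC_*(X)\in\mathcal T(G)$. We use induction on $|G/G_0|$. If $G=G_0$, then $\CC_*(X)$ is homotopy equivalent to a finite projective resolution, and we are done.

Every finite subgroup of $G$ embeds in $G/G_0$. Hence each non-trivial finite subgroup contains exactly one subgroup $P$ of order $p$, and $P$ is central in its normalizer $N_P$. The singular set $X^{\sing}$ is therefore the disjoint union of the contractible spaces $X^P$, and
\begin{equation}\label{eq:sing}
\CC_*(X^{\sing})=\bigoplus_{(P)}\IF_pG\otimes_{\IF_pN_P}\CC_*(X^P),
\end{equation}
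where $(P)$ runs over the conjugacy classes of subgroups of order $p$. The relative complex $\CC_*(X,X^{\sing})$ is bounded and free. For each $\IF_pG$-module $M$ we obtain a natural long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\Ext^j\big(\CC_*(X,X^{\sing}),M\big)\to H^j(G;M)\to\prod_{(P)}H^j(N_P;M)\to\cdots .
\end{equation}
The group $G$ is of type $\FP_\infty$ over $\IF_p$. So, for $j>\dim X$, the product in \eqref{eq:les} preserves filtered colimits in $M$, and so does each of its factors.

We claim that there are finitely many classes $(P)$. For even $j$, the restriction $H^j(G/G_0;\IF_p)\to H^j(P;\IF_p)$ is non-zero, so $H^j(N_P;\IF_p)\neq0$. Suppose that $(P_1),(P_2),\dots$ are distinct classes. Let $M$ be the trivial module with basis $m_1,m_2,\dots$, and choose $0\neq y_i\in H^j(N_{P_i};\IF_p)$ for some even $j>\dim X$. The family $(y_i\otimes m_i)_i$ does not come from a finite dimensional submodule of $M$. This is a contradiction.

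Next we show that $Z_P=G_0\cap N_P$ is of type $\FP$ over $\IF_p$. Every $\IF_pN_P$-module is a natural summand of the restriction of its induction to $G$. Hence $H^j(N_P;-)$ preserves filtered colimits of $\IF_pN_P$-modules for $j>\dim X$. By Shapiro's Lemma, the same holds for the subgroup $Z_P\times P$, which has finite index. For an $\IF_pZ_P$-module $M$ with trivial $P$-action, the K\"unneth formula gives a natural isomorphism
\[
H^j(Z_P\times P;M)\cong\bigoplus_{i\leq j}H^i(Z_P;M).
\]
So all the functors $H^i(Z_P;-)$ preserve filtered colimits, and $Z_P$ is of type $\FP_\infty$ over $\IF_p$. It acts freely on the finite dimensional contractible complex $X^P$, so it is of type $\FP$.

The quotient of $N_P/P$ by $Z_P$ is a cyclic $p$-group of order less than $|G/G_0|$, and $X^P$ is a model for $\underline E(N_P/P)$. By induction, $\CC_*(X^P)\in\mathcal T(N_P/P)$. The sum \eqref{eq:sing} is finite, so $\CC_*(X^{\sing})\in\mathcal T(G)$.

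Each $N_P$ is now known to be of type $\FP_\infty$ over $\IF_p$. By \eqref{eq:les} and the Five Lemma, all the functors $\Ext^j(\CC_*(X,X^{\sing}),-)$ preserve filtered colimits. Brown's criterion gives $\CC_*(X,X^{\sing})\in\mathcal T(G)$. The chain complex sequence of the pair $(X,X^{\sing})$ splits in each degree, so it is an exact triangle in the homotopy category. Hence $\CC_*(X)\in\mathcal T(G)$.
\end{proof}

\section{The congruence}\label{sec:congruence}

Keep the notation of Theorem~\ref{the:congruence} and of Section~\ref{sec:traces}. For an equivariant endomorphism $a$ of $\IZ[S]$, let $a^u$ be the endomorphism of $\IZ[S^u]$ with coefficients $a(x,y)$, for $x,y\in S^u$. It is linear over $Z_{G_0}(u)$ and commutes with $s$. On $S^u$ we use the notions of Section~\ref{sec:traces} for the group $Z_{G_0}(u)$ in place of $G_0$. The centralizer of $s$ in this group is again $Z$.

We need three observations. Fix $k\geq0$ and put $N=p^k$, so that $N\geq k+1$.
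\begin{enumerate}
\item[(a)] One has $(ab)^u\equiv a^ub^u\bmod p$ for equivariant maps $a,b$, also between different sets. The omitted terms of the matrix product form $\langle u\rangle$-orbits of length divisible by $p$.
\item[(b)] If $a$ is finite modulo $p$, then so is $a^u$. Indeed, if $u$ fixes $x$ and $gx$, with $g\in G_0$, then $g$ commutes with $u$ by freeness. So each $G_0$-orbit contains at most one $Z_{G_0}(u)$-orbit of fixed points.
\item[(c)] If $a$ is finite modulo $p$, then $a^N$ is finite modulo $p^{k+1}$. To see this, write $a=a'+pa''$ with $a'$ finite and expand.
\end{enumerate}

\begin{lemma}\label{lem:congruence}
Let $a$ be an equivariant endomorphism of $\IZ[S]$ which is finite modulo $p$. Let $b$ be an equivariant endomorphism of $\IZ[S^u]$ with $b\equiv a^u\bmod p$. Then
\[
\tau_s(a^N)=\tau_s(b^N)\qquad\text{in }\IZ/p^{k+1}.
\]
\end{lemma}

\begin{proof}
Let $W$ be the set of sequences $\gamma=(x_i)_{i\in\IZ}$ in $S$ with $x_{i+N}=sx_i$. Put
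\[
w_a(\gamma)=\prod_{i=0}^{N-1}a(x_i,x_{i+1}).
\]
Define $w_b(\gamma)$ in the same way if $\gamma$ lies in $S^u$, and as zero otherwise. The two sides of the claimed equation are the sums of $w_a$ and of $w_b$ over $Z\backslash W$.

The shift $\rho$ of sequences commutes with $Z$ and preserves both weights. It has finite order, since $\rho^N=s$. If $w_a(\gamma)$ is non-zero modulo $p^{k+1}$, then one of its $N\geq k+1$ factors is prime to $p$. So some shift of $\gamma$ begins in a fixed finite union of $G_1$-orbits, namely one carrying the image of $a$ modulo $p$. By Lemma~\ref{lem:finite}, only finitely many $Z$-orbits contribute. The same applies to $w_b$.

Suppose that $\rho^i\gamma=z\gamma$ with $z\in Z$. Then $z$ has finite order, because $Z$ acts freely, and therefore $z=1$. So the $\rho$-orbit of $\gamma$ has the same length $\ell$ in $W$ and in $Z\backslash W$. It suffices to prove that
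\begin{equation}\label{eq:orbit}
\ell\cdot\big(w_a(\gamma)-w_b(\gamma)\big)\equiv0\pmod{p^{k+1}}.
\end{equation}

Write $\ell=p^jm$ with $m$ prime to $p$. If $j>k$, there is nothing to prove. If $j\leq k$, then $\ell$ divides $Nm$, so $s^m=\rho^{Nm}$ fixes every $x_i$. As $u$ is a power of $s^m$, the sequence $\gamma$ lies in $S^u$. The sequences $a(x_i,x_{i+1})$ and $b(x_i,x_{i+1})$ are congruent modulo $p$. They have the periods $N$ and $\ell$, and hence the period $p^j$. Thus $w_a(\gamma)$ and $w_b(\gamma)$ are $p^{k-j}$-th powers of integers that are congruent modulo $p$. They are therefore congruent modulo $p^{k-j+1}$, which proves \eqref{eq:orbit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:congruence}]
Apply Proposition~\ref{prop:domination} to $G_0\langle u\rangle$. It gives a map $\bar h$ of degree one on $\CC_*(X;\IF_p)$, linear over $G_0\langle u\rangle$, such that $1-\partial\bar h-\bar h\partial$ is finite. The order of $v$ is prime to $p$. Averaging $\bar h$ over conjugation by $\langle v\rangle$ preserves these properties and makes $\bar h$ linear over $G_1=G_0\langle s\rangle$.

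The invariants of a finite group in a permutation module are spanned by orbit sums, over $\IZ$ as well as over $\IF_p$. So $\bar h$ lifts to a $G_1$-linear map $h$ on $\CC_*(X;\IZ)$. Put
\[
f=1-\partial h-h\partial\ \text{ on }\CC_*(X;\IZ),\qquad
f'=1-\partial^uh^u-h^u\partial^u\ \text{ on }\CC_*(X^u;\IZ).
\]
Here $\partial^u$ is the differential of $\CC_*(X^u;\IZ)$, because the cells of $X^u$ are exactly the cells fixed by $u$. Both $f$ and $f'$ are equivariant chain maps homotopic to the identity, and hence so are their powers.

By (a) we have $f'\equiv f^u\bmod p$. By (b) and (c), the maps $f^N$ and $(f')^N$ are finite modulo $p^{k+1}$. Consequently $Z_{G_0}(u)$ is of type $\FP$ over $\IZ/p^{k+1}$, and these two maps compute $\lambda_s(X;\IZ/p^{k+1})$ and $\lambda_s(X^u;\IZ/p^{k+1})$. Lemma~\ref{lem:congruence}, applied in each degree, shows that the two elements agree.

Finally, $u$ acts trivially on $X^u$ and centralizes $Z_{G_0}(u)$. Hence $\lambda_s(X^u;\IZ/p^{k+1})=\lambda_v(X^u;\IZ/p^{k+1})$. Since $k\geq0$ was arbitrary, naturality in the coefficient ring completes the proof.
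\end{proof}

\end{document}
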